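# Kakutani's theorem for Gaussian random fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a strongly locally nondeterministic Gaussian field hits a bounded Borel set of space-time with probability comparable to an explicit capacity of that set. No Markov property, stationarity or scaling is assumed. In particular, the polar sets of fractional Brownian motion $\mathbb R^N\to\mathbb R^d$ are exactly the sets of zero Riesz capacity of order $d-N/H$. The analogous statements hold for the fractional Brownian sheet and the linear stochastic heat equation. The case of a single point proves a conjecture of Hakiki, Lee and Xiao.

## 1. Introduction

### 1.1 Previous results

Kakutani's theorem [Kak] says that Brownian motion hits a compact set with positive probability if and only if the set has positive capacity. Watson and Doob treated space-time sets; see [Do, KX]. Khoshnevisan and Shi [KS] proved Kakutani's theorem for the Brownian sheet. Dalang and Nualart [DN] extended it to hyperbolic SPDEs, and Lee and Xiao [LX] studied product sets $E\times F$ for the sheet. These proofs rely on Markov properties or independent increments.

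For other Gaussian fields, including fractional Brownian motion, the characterization of polar sets has remained open; see the introductions of [HLX, LSXY, DNP]. Suppose the increments have size $\sum_i|s_i-t_i|^{H_i}$, and put $Q=\sum_i1/H_i$. The best general bounds are
$$c\,\mathcal C_{d-Q}(F)\le \mathbb P(X(T)\cap F\ne\emptyset)\le C\,\mathcal H^{d-Q}(F),$$
with Riesz capacity on the left and Hausdorff measure on the right [Te, X, BLX, DKN]. They do not decide polarity for sets of zero capacity and positive measure.

Some such sets have been treated:

- Points are polar when $d=Q$, by Mueller and Tribe [MT] for the random string and by Dalang, Mueller and Xiao [DMX] for a large class of fields. The latter builds on Talagrand [T98].
- Lee, Song, Xiao and Yuan [LSXY] proved polarity under a Minkowski-content condition.
- Hakiki, Lee and Xiao [HLX] conjectured an integral test for polarity of points when the increments have regularly varying size $\sigma$. They proved its necessity, and its sufficiency for $\sigma(r)=r^H\log^\gamma(1/r)$.

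We close the gap for all Borel sets, including sets that depend on time.

### 1.2 The main theorem

Let $(T,\rho)$ be a compact doubling metric space: every ball is covered by a bounded number of balls of half the radius. Let $(X_t)_{t\in T}$ be a centered $\mathbb R^d$-valued Gaussian field with continuous paths, on a complete probability space. Assume throughout that
$$\mathbb E|X_s-X_t|^2\le C\rho(s,t)^2.\tag{A}$$
The field is *strongly locally nondeterministic* if, for some $c,r_0>0$,
$$\operatorname{Cov}\big(X_t\mid X_s:\ s\in T,\ \rho(s,t)\ge r\big)\succeq cr^2I\qquad(t\in T,\ 0<r\le r_0).\tag{SLND}$$

Put $g(v,x)=(2\pi v)^{-d/2}e^{-|x|^2/(2v)}$. The energy of a finite measure $\mu$ on $T\times\mathbb R^d$ is
$$\mathcal E_\rho(\mu)=\sup_{\varepsilon>0}\iint g\big(\rho(s,t)^2+\varepsilon,\,x-y\big)\,\mu(dt\,dx)\,\mu(ds\,dy).$$
For Borel $G\subset T\times\mathbb R^d$, define
$$\operatorname{Cap}(G)=\sup\{1/\mathcal E_\rho(\mu):\mu\text{ a probability measure carried by }G\},$$
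$$\operatorname{Hit}(G)=\{\exists t\in T:(t,X_t)\in G\}.$$

**Theorem 1.** *Assume (A) and (SLND). There is $C<\infty$ such that, for every Borel $G\subset T\times\mathbb R^d$,*
$$\mathbb P(\operatorname{Hit}(G))\le C\operatorname{Cap}(G).$$
*For each $M$ there is $c_M>0$ such that $\mathbb P(\operatorname{Hit}(G))\ge c_M\operatorname{Cap}(G)$ whenever $G\subset T\times\{|x|\le M\}$.*

The upper bound is the new assertion. Theorem 2 in Section 2 gives the same conclusion under a weaker hypothesis.

### 1.3 Consequences

For a kernel $\Phi$, let $\mathcal C_\Phi(F)$ be the reciprocal of the infimum of $\iint\Phi\,d\mu\,d\mu$ over probability measures on $F$. The Riesz capacity $\mathcal C_\beta$ has kernel $|x-y|^{-\beta}$, $\log(e+|x-y|^{-1})$ or $1$, according as $\beta>0$, $\beta=0$ or $\beta<0$. Boxes are compact with nonempty interior.

**Corollary A (Kakutani's theorem).** *Let $X$ have $d$ independent coordinates, all distributed as one of the following:*

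1. *fractional Brownian motion of index $H\in(0,1)$ on a box $T\subset\mathbb R^N\setminus\{0\}$, with $Q=N/H$;*
2. *the fractional Brownian sheet with indices $H_i\in(0,1)$ on a box $T\subset(0,\infty)^N$, with $Q=\sum_i1/H_i$;*
3. *the solution of $\partial_tu=\partial_x^2u+\dot W$, $u(0,\cdot)=0$, with space-time white noise, on a box $T\subset(0,\infty)\times\mathbb R$, with $Q=6$.*

*Then, uniformly over Borel sets $F\subset\{|x|\le M\}$,*
$$\mathbb P(X(T)\cap F\neq\emptyset)\asymp\mathcal C_{d-Q}(F).$$

The next statement concerns the fields of [HLX]. These are continuous centered Gaussian fields on $\mathbb R^N$ with $X_0=0$, stationary increments and i.i.d. coordinates. For a continuous nondecreasing $\sigma$ on $[0,\delta_0]$, regularly varying at $0$ with index in $(0,1)$, each coordinate $X^1$ satisfies
$$\begin{aligned}&\|X^1_s-X^1_t\|_2\le C\sigma(|s-t|)&&(|s-t|\le\delta_0),\\&\operatorname{Var}(X^1_t\mid X^1_s:r\le|s-t|\le\delta_0)\ge c\sigma(r)^2&&(0<r\le|t|\wedge\delta_0).\end{aligned}\tag{1}$$

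**Corollary B.** *For these fields, a Borel set $F$ is almost surely missed by $X(\mathbb R^N\setminus\{0\})$ if and only if $\mathcal C_\Phi(F)=0$, where*
$$\Phi(x,y)=\int_0^{\delta_0}\frac{r^{N-1}\,dr}{(\sigma(r)\vee|x-y|)^d}.$$
*In particular, points are polar if and only if $\int_0^{\delta_0}r^{N-1}\sigma(r)^{-d}\,dr=\infty$, as conjectured in [HLX].*

**Corollary C (arbitrary time sets).** *Let $X$ be as in Theorem 1 or 2, let $E\subset T$ be compact, and fix $x\in\mathbb R^d$. Then $\mathbb P(x\in X(E))\asymp\mathcal C_{\rho^{-d}}(E)$. Hence $X(E)$ has positive Lebesgue measure with positive probability if and only if $\mathcal C_{\rho^{-d}}(E)>0$.*

*If $X'$ is an independent such field on $(T',\rho')$ and $E'\subset T'$ is compact, then*
$$\mathbb P(X(E)\cap X'(E')\ne\emptyset)\asymp\mathcal C_{(\rho\vee\rho')^{-d}}(E\times E').$$

For fractional Brownian motion the first criterion reads $\mathcal C_{Hd}(E)>0$. Thus Kahane's sufficient condition [Kah] for an image of positive measure is also necessary. For the Brownian sheet this is due to Khoshnevisan [Kh].

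### 1.4 The idea

As in [KS], we apply a maximal inequality to conditional expectations of an occupation functional. Without a Markov property, conditioning creates a drift. At a hitting time, this drift could be large on exactly the scales that carry the potential.

We control the drift using the inequality we want to prove. On a finite index set, let $K<\infty$ be the best constant in the upper bound over *all space-time sets*. A Cameron–Martin shift of the field is a shear of the target, and shears change capacity by a controlled factor. So the field is subgaussian on each hitting event, relative to the mass $K\operatorname{Cap}$. This bounds the contribution of drifts larger than $L$ and gives
$$K\le Ce^{L^2}+CK/L.$$
Taking $L$ large bounds $K$ independently of the index set.

### 1.5 Quoted results

Besides textbook tools, we use three results.

- **Assouad [As].** If $(T,\delta)$ is a doubling metric space and $0<\theta<1$, then $(T,\delta^\theta)$ has a bi-Lipschitz embedding into some $\mathbb R^m$.
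- **Stable densities [BG].** For $0<\alpha<1$, the probability density $\pi_u$ on $\mathbb R^m$ with characteristic function $e^{-u|t|^{2\alpha}}$ satisfies $\pi_u(\omega)\asymp\min(u^{-m/(2\alpha)},u|\omega|^{-m-2\alpha})$.
- **Talagrand's comparison theorem [T87], [T05, Theorem 2.1.5].** Let $(\xi_i)$ be a finite centered Gaussian family. Suppose a family $(Y_i)$ satisfies
$$\mathbb P(|Y_i-Y_j|>u)\le2\exp\big(-u^2/(b^2\|\xi_i-\xi_j\|_2^2)\big)\qquad(u>0).$$
Then $\mathbb E\max_{i,j}|Y_i-Y_j|\le Cb\,\mathbb E\max_i\xi_i$, with $C$ universal.

## 2. A more general hypothesis

Let $\mathscr G$ be a closed linear space of centered jointly Gaussian variables containing the coordinates of $X$. Call $X$ *admissible* if it satisfies (A) and the following two conditions.

**(S)** For some $q>1$, the function $\rho^q$ is comparable to a metric.

**(P)** We have $\operatorname{Cov}(X_t)\succeq cI$ for all $t$. Moreover, there are σ-fields $\mathcal F_t^j$ ($t\in T$, $1\le j\le J$), each generated by a subset of $\mathscr G$, such that:

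- **(P1)** $X_t$ is $\mathcal F^j_t$-measurable;
- **(P2)** $\mathbb E\max_{t\in S}|\mathbb E[Y\mid\mathcal F^j_t]|^2\le C\,\mathbb EY^2$ for all $Y\in L^2$ and all finite $S\subset T$;
- **(P3)** for $s\ne t$ there is $j=j(t,s)$ with $\operatorname{Cov}(X_s\mid\mathcal F^j_t)\succeq c\rho(s,t)^2I$.

**Theorem 2.** *The conclusions of Theorem 1 hold for every admissible field.*

Under (S), apply Assouad's theorem with $\theta\in(1/q,1)$ to a metric comparable to $\rho^q$. We may then assume
$$T\subset\mathbb R^m,\qquad\rho(s,t)\asymp|s-t|^\alpha,\qquad\alpha=1/(q\theta)\in(0,1).\tag2$$

The next lemma reduces Theorem 1 to Theorem 2. Its first half is in the spirit of Tyson and Wu [TW].

**Lemma 3.** *(A) and (SLND) imply admissibility.*

*Proof.* Taking $r=r_0$ gives $\operatorname{Cov}(X_t)\succeq cI$. After decreasing $c$, (SLND) holds for all $r\le\operatorname{diam}T$. Therefore $\varrho(s,t):=\|X_s-X_t\|_2\asymp\rho(s,t)$. Also, there is $a\in(0,1)$ such that, in $L^2(\Omega;\mathbb R^d)$, the distance from $X_u$ to the line through $X_s$ and $X_t$ is at least $a\min(\varrho(u,s),\varrho(u,t))$.

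Choose $\eta\in(0,1/2)$ with $\beta:=(1/2-\eta)/\sqrt{1-a^2}>1/2$. Then choose $q>1$ with $2\beta^q\ge1$. We claim that every chain $t_0,\dots,t_p$ satisfies
$$\sum_{i=1}^p\varrho(t_{i-1},t_i)^q\ge\eta^q\ell^q,\qquad\ell=\varrho(t_0,t_p).$$

We use induction on $p$. The claim is clear if some step has length at least $\eta\ell$, which covers $p=1$. Otherwise, project the $X_{t_i}$ orthogonally onto the line through $X_{t_0}$ and $X_{t_p}$. For some $0<i<p$, the projection lies within $\eta\ell$ of the midpoint. By Pythagoras, $b=\min(\varrho(t_0,t_i),\varrho(t_i,t_p))$ satisfies
$$b^2\ge(1/2-\eta)^2\ell^2+a^2b^2.$$
Hence $b\ge\beta\ell$. By induction the two subchains contribute at least $2\eta^q\beta^q\ell^q\ge\eta^q\ell^q$, proving the claim.

The infimum of these sums over chains is thus a metric comparable to $\rho^q$. This proves (S).

Now use (2) and take the $2m$ families
$$\mathcal F_t^{i,\pm}=\sigma(X_u:u\in T,\ \pm u_i\le\pm t_i).$$
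They satisfy (P1). Each family is totally ordered by inclusion, so (P2) is Doob's inequality. Given $s\ne t$, choose $i$ and a sign with $\pm(s_i-t_i)\ge|s-t|/\sqrt m$. Every $u$ in the corresponding half-space has $\rho(u,s)\ge c\rho(t,s)$. So (SLND) gives (P3). ∎

In Sections 3 and 4, $X$ is admissible. Constants $c,C$ may change from line to line and depend only on the field and $(T,\rho)$, unless indicated otherwise.

## 3. Preliminary estimates and the lower bound

We use two elementary inequalities:
$$g(v,x)\le(v'/v)^{d/2}g(v',x)\qquad(v\le v'),\tag3$$
$$g(v,x+u)\le2^{d/2}e^{|u|^2/(2v)}g(2v,x).\tag4$$

**Lemma 4.**

*(a) If $\rho'$ is a metric comparable to $\rho$, then $\mathcal E_{\rho'}(\mu)\asymp\mathcal E_\rho(\mu)$, uniformly in $\mu$.*

*(b) Let $h:T\to\mathbb R^d$ satisfy $|h(s)-h(t)|\le\lambda\rho(s,t)$, and put $G-h=\{(t,x-h(t)):(t,x)\in G\}$. Then*
$$\operatorname{Cap}(G-h)\le Ce^{\lambda^2/2}\operatorname{Cap}(G).$$

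*Proof.* (a) Use (2). For $a,\varepsilon>0$, Fourier inversion gives
$$\iint g(a|s-t|^{2\alpha}+\varepsilon,x-y)\,d\mu\,d\mu=\frac1{(2\pi)^d}\int_{\mathbb R^d}\int_{\mathbb R^m}e^{-\varepsilon|\zeta|^2/2}\,\pi_{a|\zeta|^2/2}(\omega)\,|\hat\mu(\omega,\zeta)|^2\,d\omega\,d\zeta.\tag5$$
By the stable density bounds, $\pi_{au}(\omega)\asymp\pi_u(\omega)$ uniformly in $u$ and $\omega$, for each fixed $a$. So the quantities (5) for two values of $a$ are comparable, uniformly in $\varepsilon$ and $\mu$. By (3), each of $\mathcal E_\rho$ and $\mathcal E_{\rho'}$ lies between constant multiples of the suprema over $\varepsilon$ of two such quantities.

(b) Let $\mu$ be a probability measure on $G-h$. Its image $\mu'$ under $(t,x)\mapsto(t,x+h(t))$ is carried by $G$. By (4) and (a),
$$\mathcal E_\rho(\mu')\le2^{d/2}e^{\lambda^2/2}\mathcal E_{\sqrt2\rho}(\mu)\le Ce^{\lambda^2/2}\mathcal E_\rho(\mu).\qquad∎$$

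By part (a), we may replace $\rho$ by a comparable metric. For the rest of the proof of Theorem 2 we take
$$\rho(s,t)=\kappa|s-t|^\alpha,$$
with $\kappa$ so small that **$\operatorname{diam}T\le1$ and (P3) holds with $c=2$**. We write $\mathcal E=\mathcal E_\rho$. By (5), the supremum defining $\mathcal E$ is now an increasing limit as $\varepsilon\downarrow0$.

Points of $T\times\mathbb R^d$ are written $z=(t,x)$ and $w=(s,y)$. We use the metric $\Delta(z,w)=\rho(s,t)\vee|x-y|$, with closed balls $B(z,r)$.

**Lemma 5.**

*(a) The density of $X_t$ lies between $ce^{-C|x|^2}$ and $Ce^{-c|x|^2}$. For $s\neq t$, the density of $(X_t,X_s)$ is at most $Cg(C\rho(s,t)^2,x-y)$.*

*(b) For $p\ge1$, we have $\mathbb E\sup_{s:\rho(s,t)\le r}|X_s-X_t|^p\le C_pr^p$.*

*(c) For all $z$ and $r>0$, we have $\mathbb P(\operatorname{Hit}(B(z,r)))\le Cr^d$.*

*Proof.* (a) The first assertion follows from $cI\preceq\operatorname{Cov}(X_t)\preceq CI$. The covariance matrix of $(X_t,(X_s-X_t)/\rho(s,t))$ is bounded above. Its determinant is bounded below, since (P1) and (P3) give $\operatorname{Cov}(X_s\mid X_t)\succeq2\rho(s,t)^2I$. So this vector has density at most $Ce^{-c|\cdot|^2}$. A change of variables gives the second assertion.

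(b) By doubling, a ball of radius $r$ is covered by $C(r/\varepsilon)^C$ balls of radius $\varepsilon\le r$. Apply Dudley's entropy bound and Gaussian concentration.

(c) We use the regression argument of [BLX]. We may assume $r$ is small. For $\rho(s,t)\le r$, write
$$X_s-X_t=\Lambda_sX_t+Y_s,$$
where the process $Y$ is independent of $X_t$ and the matrices $\Lambda_s$ satisfy $\|\Lambda_s\|\le C_0r$. By (b), $W=r+\sup_s|Y_s|$ satisfies $\mathbb EW^d\le Cr^d$.

A hit implies $|X_t-x|\le W+C_0r|X_t|$. If $C_0r\le1/8$, it follows that
$$|X_t-x|\le4W\qquad\text{or}\qquad|X_t-x|\le4C_0r|x|\le|x|/2.$$
By independence and (a), the first event has probability at most $C\,\mathbb EW^d$. The second has probability at most $C(r|x|)^de^{-c|x|^2}\le Cr^d$. ∎

**Proof of the lower bound in Theorem 2.** Restricting a measure decreases its energy, so $\operatorname{Cap}$ is inner regular. We may therefore assume $G$ is compact. Let $\mu$ be a probability measure on $G$ of finite energy, and put
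$$Z_\varepsilon=\int g(\varepsilon,X_t-x)\,\mu(dt\,dx),\qquad0<\varepsilon\le1.$$
Lemmas 5(a) and 4(a) give $\mathbb EZ_\varepsilon\ge c_M$ and
$$\mathbb EZ_\varepsilon^2\le C\iint g(C\rho(s,t)^2+2\varepsilon,x-y)\,d\mu\,d\mu\le C\mathcal E(\mu).$$
Off $\operatorname{Hit}(G)$, compactness gives $Z_\varepsilon\to0$. By uniform integrability and Cauchy–Schwarz,
$$c_M\le\liminf_{\varepsilon\to0}\mathbb E[Z_\varepsilon;\operatorname{Hit}(G)]\le\big(C\mathcal E(\mu)\,\mathbb P(\operatorname{Hit}(G))\big)^{1/2}.\qquad∎$$

*Remark.* The energy in [KX, LX] is written with $\varepsilon=0$, for measures with diffuse time marginal. The regularization is needed even for such measures. Take $d=1$ and $\rho=|s-t|^{1/2}$, and let $\mu$ be the law of $(1+\sum\omega_n100^{-n},\sum\omega_n5^{-n})$ for independent fair bits $\omega_n$. The unregularized kernel is bounded off the diagonal on the support of $\mu$. Yet that support is polar, by Lemma 5(c).

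## 4. The upper bound

### 4.1 Finite index sets

Fix a finite set $S\subset T$. **The constants $c,C$ below do not depend on $S$.** Give $\Sigma=S\times\mathbb R^d$ the product $dz$ of counting measure and Lebesgue measure, and write $|A|$ for the measure of $A$. Until Section 4.4, sets and balls are subsets of $\Sigma$. Define
$$k(z,w)=g(\rho(s,t)^2,x-y)\,\mathbf 1_{s\ne t},\qquad Uf(z)=f(z)+\int k(z,w)f(w)\,dw.$$

After Fourier transformation in $x$, the operator $U$ is multiplication by the positive semidefinite matrix $(e^{-|\zeta|^2\rho(s,t)^2/2})_{s,t\in S}$. Thus $U$ is self-adjoint and positive semidefinite on $L^2(\Sigma)$, with norm at most $\#S$.

If a measure on $\Sigma$ has finite energy, the terms $s=t$ and Plancherel's theorem show that it has an $L^2$ density. For $0\le f\in L^1\cap L^2$ we have $\mathcal E(f\,dz)=\langle f,Uf\rangle$. Hence, for bounded Borel $A$,
$$\operatorname{Cap}(A)=\sup\Big\{\frac{(\int f)^2}{\langle f,Uf\rangle}:\ 0\le f\in L^2(A),\ f\ne0\Big\},\tag6$$
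with $\sup\emptyset=0$.

Let $K=K(S)$ be the least constant such that
$$\mathbb P(\operatorname{Hit}(A))\le K\operatorname{Cap}(A)\quad\text{for all bounded Borel }A\subset\Sigma.\tag7$$
This constant is finite. Indeed, $\mathbb P(\operatorname{Hit}(A))\le C|A|$ by Lemma 5(a), while $f=\mathbf 1_A$ in (6) gives $\operatorname{Cap}(A)\ge|A|/\#S$.

**Lemma 6 (equilibrium measure).** *Let $G\subset\Sigma$ be bounded and Borel, with $|G|>0$. There is a measure $\nu=f\,dz$ on $G$, of total mass $\|\nu\|$, such that:*

*(a) $Uf\ge1$ a.e. on $G$, and $\mathcal E(\nu)=\|\nu\|\le\operatorname{Cap}(G)$;*

*(b) if $A,B$ are bounded Borel sets and $U(f\mathbf 1_B)\ge1/4$ on $A$, then $\operatorname{Cap}(A)\le16\,\nu(B)$.*

*Proof.* Minimize $\langle f,Uf\rangle-2\int f$ over nonnegative $f\in L^2(G)$. This functional is convex and continuous. It is coercive on that cone, since there $\langle f,Uf\rangle\ge\|f\|_2^2$. So a minimizer exists, and we fix a Borel version.

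The first variation gives $Uf\ge1$ a.e. on $G$, with equality a.e. on $\{f>0\}$. Together with (6), this proves (a).

For (b), note that $\langle f\mathbf 1_B,U(f\mathbf 1_B)\rangle\le\int_Bf\,Uf=\nu(B)$. So for $0\le\phi\in L^2(A)$, Cauchy–Schwarz gives
$$\tfrac14\int\phi\le\langle\phi,U(f\mathbf 1_B)\rangle\le\langle\phi,U\phi\rangle^{1/2}\nu(B)^{1/2}.$$
Now use (6). ∎

### 4.2 Gaussian variables on a hitting event

**Lemma 7.** *For every bounded Borel $A\subset\Sigma$ and every finite family $\xi_i\in\mathscr G^d$,*
$$\mathbb E\Big[\max_i|\xi_i|\,;\operatorname{Hit}(A)\Big]\le CK\operatorname{Cap}(A)\;\mathbb E\max_i|\xi_i|.$$

*Proof.* Working with one coordinate at a time, we may assume the $\xi_i$ are scalar.

For $\xi\in\mathscr G$, put $h(t)=\mathbb E[\xi X_t]$. By (A), $|h(s)-h(t)|\le C\|\xi\|_2\,\rho(s,t)$. The Cameron–Martin formula, (7) and Lemma 4(b) give
$$\mathbb E[e^\xi;\operatorname{Hit}(A)]=e^{\|\xi\|_2^2/2}\,\mathbb P(\operatorname{Hit}(A-h))\le p_A\,e^{C_1\|\xi\|_2^2},\tag8$$
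where $p_A=C_1K\operatorname{Cap}(A)$ and $C_1$ is a constant independent of $S$. In particular $\mathbb P(\operatorname{Hit}(A))\le p_A$, and we may assume $p_A>0$.

Extend the measure $p_A^{-1}\mathbb P(\,\cdot\cap\operatorname{Hit}(A))$ to a probability measure $\tilde{\mathbb P}$ by placing the missing mass at an extra point. Let every $\xi\in\mathscr G$ vanish at that point. Applying (8) to multiples of $\pm\xi$ and optimizing Markov's inequality gives
$$\tilde{\mathbb P}(|\xi|>u)\le2\exp\big(-u^2/(4C_1\|\xi\|_2^2)\big)\qquad(u>0).$$
This holds in particular for all differences in the family $\{0\}\cup\{\xi_i\}$. Talagrand's comparison theorem gives $\tilde{\mathbb E}\max_i|\xi_i|\le C\,\mathbb E\max_i|\xi_i|$. Multiply by $p_A$. ∎

### 4.3 Bounding the best constant

**Proposition 8.** *$K(S)\le C$.*

*Proof.* Fix a bounded Borel set $G\subset\Sigma$. Null sets are almost surely not hit, so assume $|G|>0$. Let $\nu=f\,dz$ be given by Lemma 6.

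**Step 1. Points of high density.** Put
$$\mathcal M(z)=\sup_{r>0}r^{-d}\nu(B(z,r)).$$
Let $\delta>0$ be a small constant, to be fixed in Step 2.

Each point of $\{\mathcal M>\delta\}$ is the center of a ball with $\nu(B(z,r))>\delta r^d$. The radii of these balls are bounded. By the Vitali covering lemma, the fivefold enlargements of a countable disjoint subfamily cover $\{\mathcal M>\delta\}$. Lemma 5(c) therefore gives
$$\mathbb P(\operatorname{Hit}(\{\mathcal M>\delta\}))\le C\|\nu\|/\delta.\tag9$$

By Lebesgue's differentiation theorem, $f\le C\mathcal M$ a.e. So for small $\delta$, the set
$$G'=\{z\in G:\ \mathcal M(z)\le\delta,\ Uf(z)\ge1,\ f(z)<1/4\}$$
differs from $G\cap\{\mathcal M\le\delta\}$ by a null set.

**Step 2. Selecting scales.** For $s\neq t$, let $n(t,s)$ be the integer $n\ge0$ with $2^{-n-1}<\rho(s,t)\le2^{-n}$. Put $r_n=2^{-n-4}$ and
$$A_n=\Big\{z\in G':\ f(z)+\int_{B(z,r_n)}k(z,w)\,\nu(dw)\ge\tfrac14\Big\}.$$
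We claim that, if $\delta$ is a sufficiently small constant, then
$$\int_{s\ne t}\mathbf 1_{A_{n(t,s)}}(z)\,k(z,w)\,\nu(dw)\ge\tfrac12\qquad\text{for every }z\in G'.\tag{10}$$

Fix $z\in G'$. Since $S$ is finite and $f(z)<1/4$, there is a first $n\ge0$ with $z\notin A_n$. Split $Uf(z)\ge1$ into three parts.

The first part is $f(z)$ plus the integral over $B(z,r_n)$. It is less than $1/4$.

The second part is the integral over $\{w:\rho(s,t)\le2^{-n}\}\setminus B(z,r_n)$. We have $k(z,w)\le C\rho(s,t)\Delta(z,w)^{-d-1}$. Summing over dyadic shells and using $\mathcal M(z)\le\delta$, we bound this part by
$$Cr_n\sum_{i\ge0}(2^ir_n)^{-d-1}\,\delta\,(2^{i+1}r_n)^d\le C\delta.$$
Fix $\delta$ so that this is at most $1/4$.

The third part is the integral over $\{\rho(s,t)>2^{-n}\}$, and it must be at least $1/2$. On that region $n(t,s)<n$, so $z\in A_{n(t,s)}$. This proves (10).

**Step 3. Small drift.** Put
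$$Z=\sum_{s\in S}f(s,X_s),\qquad Z^*=\sum_{j=1}^J\max_{t\in S}\mathbb E[Z\mid\mathcal F^j_t].$$
By (P2) and Lemmas 5(a), 4(a) and 6(a),
$$\mathbb E(Z^*)^2\le C\,\mathbb EZ^2\le C\mathcal E_{C\rho}(\nu)\le C\|\nu\|.\tag{11}$$

For $s\ne t$, define the normalized drift
$$D(t,s)=\frac{\mathbb E[X_s-X_t\mid\mathcal F_t^{j(t,s)}]}{\rho(s,t)}\in\mathscr G^d.$$
Write $\rho=\rho(s,t)$ and $D=D(t,s)$. Given $\mathcal F_t^{j(t,s)}$, the vector $X_s$ is Gaussian with mean $X_t+\rho D$ and covariance between $2\rho^2I$ and $C\rho^2I$. By (4), its conditional density at $y$ is at least
$$c\,g(2\rho^2,y-X_t-\rho D)\ge c\,e^{-|D|^2/2}\,g(\rho^2,y-X_t).$$
Multiply by $f(s,y)$, integrate in $y$, and sum over $s$, grouping the terms by the value of $j(t,s)$. Almost surely, for all $t\in S$ and $L\ge1$, we obtain
$$\int_{s\ne t}k((t,X_t),w)\,\mathbf 1_{\{|D(t,s)|\le L\}}\,\nu(dw)\le Ce^{L^2/2}Z^*.\tag{12}$$

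**Step 4. Large drift.** Define
$$R=\max_{t\in S}\int_{s\neq t}\mathbf 1_{A_{n(t,s)}}(t,X_t)\;k((t,X_t),w)\,|D(t,s)|\,\nu(dw).$$
We show that
$$\mathbb ER\le CK\|\nu\|.\tag{13}$$

For $s\in S$ and $n\geq0$, put
$$D_n(s)=\max\{|D(t,s)|:\ t\in S\setminus\{s\},\ n(t,s)=n\},$$
with $\max\emptyset=0$. If $O=\sup_{u:\rho(u,s)\le2^{-n}}|X_u-X_s|$, then
$$D_n(s)\le2^{n+1}\sum_j\max_{t\in S}\mathbb E[O\mid\mathcal F_t^j].$$
So (P2) and Lemma 5(b) give $\mathbb ED_n(s)\le C$.

Let $\mathscr B_n$ be the family of balls of radius $r_n$ centered at a maximal $r_n$-separated subset of $\Sigma$. These balls cover $\Sigma$. By doubling, the concentric balls $2B$, $B\in\mathscr B_n$, have overlap bounded independently of $n$ and $S$.

If $z\in A_n\cap B$ with $B\in\mathscr B_n$, then $B(z,r_n)\subset2B$. Hence $U(f\mathbf 1_{2B})(z)\ge1/4$. Lemma 6(b) gives $\operatorname{Cap}(A_n\cap B)\le16\nu(2B)$, and Lemma 7 then gives
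$$\mathbb E[D_n(s);\operatorname{Hit}(A_n\cap B)]\le CK\nu(2B).\tag{14}$$

For $w=(s,y)$, put
$$k_{n,B}(w)=\sup\{k(z,w):\ z=(t,x)\in B,\ t\ne s,\ n(t,s)=n\}.$$
The definition of $R$ gives
$$R\le\int\sum_{n\ge0}\sum_{B\in\mathscr B_n}k_{n,B}(w)\,D_n(s)\,\mathbf 1_{\operatorname{Hit}(A_n\cap B)}\,\nu(dw).$$
By (14),
$$\mathbb ER\le CK\iint\sum_{n\ge0}\sum_{B\in\mathscr B_n}k_{n,B}(w)\,\mathbf 1_{2B}(z')\,\nu(dz')\,\nu(dw).\tag{15}$$

Fix $w$ and $z'=(t',x')$, and consider a nonzero term in this double sum. Let $z=(t,x)\in B$ satisfy $n(t,s)=n$. Then $\Delta(z,z')\le3r_n\le\rho(s,t)/2$. Therefore
$$\tfrac12\rho(s,t)\le\rho(s,t')\le\tfrac32\rho(s,t),\qquad|x-x'|\le\rho(s,t).$$
It follows that $t'\ne s$ and $2^{-n-2}<\rho(s,t')<2^{-n+1}$. So at most three values of $n$ contribute, each with boundedly many balls. Moreover, by (4) and (3),
$$k(z,w)\le Cg(2\rho(s,t)^2,x'-y)\le Cg(8\rho(s,t')^2,x'-y).$$
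Thus the double sum in (15) is at most $Cg(8\rho(s,t')^2,x'-y)\mathbf 1_{s\ne t'}$. Fatou's lemma and Lemmas 4(a) and 6(a) give
$$\mathbb ER\le CK\,\mathcal E_{\sqrt8\rho}(\nu)\le CK\|\nu\|.$$
This is (13).

**Step 5. Absorption.** Suppose $(t,X_t)\in G'$ for some $t$. Split the integral (10) according to whether $|D(t,s)|\le L$. By (12),
$$\tfrac12\le Ce^{L^2/2}Z^*+R/L.$$
Hence (11), (13) and Markov's inequality give
$$\mathbb P(\operatorname{Hit}(G'))\le\mathbb P(Z^*\ge ce^{-L^2/2})+\mathbb P(R\ge L/4)\le\big(Ce^{L^2}+CK/L\big)\|\nu\|.$$
Add (9) and use $\|\nu\|\le\operatorname{Cap}(G)$. Since $G$ was arbitrary, the minimality of $K$ gives
$$K\le C_2e^{L^2}+C_2K/L\qquad(L\ge1),$$
with $C_2\ge1$ independent of $S$ and $L$. Take $L=2C_2$. Since $K$ is finite, $K\le2C_2e^{4C_2^2}$. ∎

### 4.4 Passage to the limit

Let $G\subset T\times\mathbb R^d$ be compact, with $p=\mathbb P(\operatorname{Hit}(G))>0$. Let $G_\eta$ be its closed $\eta$-neighborhood. Choose increasing finite sets $S_i$ whose union is dense in $T$.

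On $\operatorname{Hit}(G)$, path continuity shows that $G_\eta\cap(S_i\times\mathbb R^d)$ is hit for all large $i$. So Proposition 8 gives $p\le C\operatorname{Cap}(G_\eta)$.

Choose probability measures $\mu_\eta$ on $G_\eta$ with $\mathcal E(\mu_\eta)\le2C/p$. Along a sequence $\eta\to0$, they converge weakly to a probability measure $\mu$ on $G$. The energy is a supremum of weakly continuous functionals, so $\mathcal E(\mu)\le2C/p$. Hence $p\le2C\operatorname{Cap}(G)$.

Finally, the hitting functional of the graph of $X$, a random compact set, is a Choquet capacity. By the capacitability theorem, its value on a Borel set is the supremum of its values on compact subsets. This completes the proofs of Theorems 2 and 1. ∎

## 5. Proofs of the corollaries

### 5.1 The examples are admissible

**Fractional Brownian motion.** Take $\rho=|s-t|^H$. Then (A) is immediate, and (SLND) follows from Pitt's bound [Pi, Lemma 7.1]:
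$$\operatorname{Var}(X^1_t\mid X_s^1:|s-t|\ge r)\ge cr^{2H}\qquad(0<r\le|t|).$$

**The heat equation.** Take $\rho=|t-s|^{1/4}+|x-y|^{1/2}$. Condition (A) is the classical increment estimate. Condition (SLND) is also known, and has the following short proof.

Fix $p\in T$ and a small $r$. Let $h$ be a smooth bump function, scaled by $r^4$ in time and $r^2$ in space, with $h(p)=1$ and support in $\{\rho(\cdot,p)<r\}$. Put $\xi=\int(\partial_t-\partial_x^2)h\,dW$. Then $\|\xi\|_2\le C/r$, and Duhamel's formula gives $\mathbb E[\xi u(p')]=h(p')$ for all $p'$. If $Y$ is a linear combination of values of $u$ at distance at least $r$ from $p$, then
$$1=\mathbb E[\xi(u(p)-Y)]\le Cr^{-1}\|u(p)-Y\|_2.$$
This is (SLND).

**The fractional Brownian sheet.** Take $\rho=\sum_i|s_i-t_i|^{H_i}$ on $T=\prod_iI_i$. This metric is doubling, and (S) holds with $q=1/\max_iH_i$.

Let $b_i$ be fractional Brownian motion of index $H_i$ on $I_i$, with closed linear span $\mathscr K_i$. The Gaussian space of each coordinate of $X$ is isometric to $\bigotimes_i\mathscr K_i$, with $X^1_t$ corresponding to $\bigotimes_ib_i(t_i)$. This gives (A) and $\operatorname{Cov}(X_t)\succeq cI$.

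Fix $e\in\{\pm1\}^N$. In every coordinate of $X$, let $\Pi^i_u$ project the $i$-th tensor factor onto the closed span of $\{b_i(v):v\in I_i,\ e_iv\le e_iu\}$. These projections commute for different $i$. Let $\mathcal F_t^e$ be generated by the range of $\prod_i\Pi^i_{t_i}$. Then (P1) holds.

Conditioning on the range of a projection $\Pi$ maps $e^{\xi-\|\xi\|_2^2/2}$ to $e^{\Pi\xi-\|\Pi\xi\|_2^2/2}$. These exponentials span a dense subspace of $L^2(\sigma(X))$. So $\mathbb E[\,\cdot\mid\mathcal F^e_t]$ is the composition of $N$ conditional expectations, each from a one-parameter filtration. Applying Doob's inequality $N$ times, as in Cairoli's inequality, gives (P2).

If $e_i(s_i-t_i)\ge0$ for all $i$, then Pitt's bound gives, for each $i$,
$$\operatorname{Var}(X^1_s\mid\mathcal F^e_t)\ge\|(I-\Pi^i_{t_i})X^1_s\|_2^2\ge c|s_i-t_i|^{2H_i}.$$
This proves (P3).

**The fields of Corollary B.** Let $T$ be a cube with $\operatorname{diam}T\le\min(\delta_0,\operatorname{dist}(0,T))$, and put $\rho(s,t)=\|X^1_s-X^1_t\|_2$. By (1), $\rho(s,t)\asymp\sigma(|s-t|)$ on $T$. Regular variation with positive index shows that $\rho$ is doubling.

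For small $r$, let $r'$ be the least solution of $C\sigma(r')=r$, with $C$ as in (1). Then $\rho(s,t)\ge r$ implies $r'\le|s-t|\le\delta_0$. So the second line of (1) gives (SLND).

### 5.2 Targets that do not depend on time

**Lemma 9.** *Let $T\subset\mathbb R^N$ be a box, with a metric of the form $\rho(s,t)^2=\psi(t-s)$, where $\psi$ is continuous and negative definite on $\mathbb R^N$. Let $V(r)$ be the Lebesgue measure of $\{(s,t)\in T^2:\rho(s,t)\le r\}$. Suppose that $V(r/b)\le V(r)/2$ for some $b>1$ and all small $r$. Then, uniformly over Borel $F\subset\{|x|\le M\}$,*
$$\operatorname{Cap}(T\times F)\asymp\mathcal C_\Psi(F),\qquad\Psi(x-y)=\int_T\int_T\frac{ds\,dt}{(\rho(s,t)\vee|x-y|)^d}.$$

*Proof.* Extend the energy to measures on $\mathbb R^N\times\mathbb R^d$ using the kernels $g(\psi(t-s)+\varepsilon,x-y)$. These kernels are nonnegative, positive definite and translation invariant.

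Let $\mu$ be a probability measure on $T\times F$ with second marginal $\mu_2$. Let $\bar\mu$ be the integral, over $u\in T-T$, of the translates of $\mu$ by $(u,0)$. Then $\bar\mu\ge\lambda_T\otimes\mu_2$, where $\lambda_T$ is Lebesgue measure on $T$. By Cauchy–Schwarz,
$$\mathcal E_\rho(\lambda_T\otimes\mu_2)\le\mathcal E_\rho(\bar\mu)\le C\mathcal E_\rho(\mu).$$
So, up to constants, only measures proportional to $\lambda_T\otimes\mu_2$ are needed to compute $\operatorname{Cap}(T\times F)$.

By Fourier inversion, $v\mapsto\iint g(v,x-y)\,d\mu_2\,d\mu_2$ is continuous and decreasing on $(0,\infty)$. Monotone convergence gives
$$\mathcal E_\rho(\lambda_T\otimes\mu_2)=\iint\Gamma(x-y)\,d\mu_2\,d\mu_2,\qquad\Gamma(x)=\int_T\int_Tg(\rho(s,t)^2,x)\,ds\,dt.$$

It remains to show that $\Gamma\asymp\Psi$ on bounded sets. We always have $g(\rho^2,x)\le C(\rho\vee|x|)^{-d}$. The reverse inequality holds, with another constant, where $\rho>|x|/b$. For small $|x|$, the hypothesis on $V$ shows that the region $\{\rho\le|x|/b\}$ contributes no more to $\Psi(x)$ than $\{|x|/b<\rho\le|x|\}$ does. For $|x|$ bounded away from $0$ and $\infty$, both functions are comparable to $1$. ∎

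**Proof of Corollary A.** In all three cases $\rho$ is comparable to $(\sum_i|s_i-t_i|^{2H_i})^{1/2}$, with $\sum_i1/H_i=Q$. By Lemma 4(a) we may use this metric. Its square is negative definite, and $V(r)\asymp r^Q$. So Lemma 9 applies, and on bounded sets $\Psi$ is comparable to the Riesz kernel of order $d-Q$. Apply Theorem 2. ∎

**Proof of Corollary B.** Cover $\mathbb R^N\setminus\{0\}$ by countably many cubes $T$ as in Section 5.1. By stationarity of increments, $\rho(s,t)^2=\psi(t-s)$ with $\psi$ continuous and negative definite. The function $V$ is comparable to the $N$-th power of the generalized inverse of $\sigma$, which is regularly varying with positive index. So Lemma 9 applies.

Polar coordinates give $\Psi(x-y)\asymp\Phi(x,y)$ on bounded sets. By Theorem 1, on every such cube, a bounded Borel set $F$ is hit with positive probability exactly when $\mathcal C_\Phi(F)>0$. Unbounded sets follow by exhaustion. For a point, $\mathcal C_\Phi(\{x\})=1/\Phi(x,x)$, which gives the integral test. ∎

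**Proof of Corollary C.** For a probability measure $\mu$ on $E$,
$$\mathcal E_\rho(\mu\otimes\delta_x)=(2\pi)^{-d/2}\iint\rho(s,t)^{-d}\,\mu(ds)\,\mu(dt).$$
Theorem 2 with $G=E\times\{x\}$ gives the first assertion. The second follows by integrating over $x$.

For the last assertion, realize $X$ and $X'$ on a product probability space. Consider $X_t-X'_{t'}$ on $(T\times T',\rho\vee\rho')$, with the σ-fields $\mathcal F^j_t\vee\mathcal F'^{\,j'}_{t'}$. Doubling, (A), (S), (P1) and nondegeneracy are immediate. Conditional covariances add, which gives (P3). Applying (P2) in each factor in turn gives (P2) for the product. So this field is admissible, and the first assertion applies with $x=0$. ∎
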